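\documentclass[twocolumn,prl]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\Df}{D_{\rm f}}

\begin{document}

\title{Dispersion Coefficients in Random Beds by Energy Estimates
and Invariant Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a diffusing tracer in Stokes flow through a
three-dimensional random bed of fixed spheres. We prove two-sided
bounds on the longitudinal dispersion coefficient that match, up to
constants, at all times and all P\'eclet numbers, for any volume
fraction. The coefficient does not diverge at long times. It grows,
however, as the square of the P\'eclet number, and not as $\Pe$ or
$\Pe\ln\Pe$, because a positive fraction of the fluid is held inside
invariant tori.
\end{abstract}

\maketitle

The spreading of a solute in a bed of fixed grains limits the
resolution of a chromatographic column and sets the reach of a
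contaminant in an aquifer. Simulations led Lowe and Frenkel to propose
that the dispersion coefficient of such a bed diverges with time
\cite{LF}. Deem and Park replied with a one-loop renormalization group
calculation for dilute beds \cite{DP}. They obtained a finite
coefficient proportional to the velocity, and they concluded that
mean-field theory contains the essential physics. Here we prove,
without any closure and at any volume fraction, that the coefficient is
bounded in time but quadratic in the velocity.

Three mechanisms of dispersion have been identified by network models
and formal asymptotics \cite{Saffman,KB}. The first is the mechanical
spreading of streamlines, which contributes a term of order $\Pe$ and
whose finiteness is attributed to Brinkman screening \cite{KB,KHS}. The
second is the boundary layer on the grains, which contributes
$\Pe\ln\Pe$. The third is hold-up in regions of closed streamlines,
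which Koch and Brady found to contribute $\Pe^2$ \cite{KB}. Whether
such regions survive in a disordered bed is not obvious. The known
eddies belong to symmetric geometries, an arbitrarily weak asymmetry
can open them, and pore-scale flow in three dimensions is expected to
be chaotic \cite{Lester}. The rigorous theory is conditional.
Dispersion is finite if the velocity satisfies an infrared condition
\cite{AM}, and in periodic flows it is quadratic exactly when a
suitable first integral exists \cite{BGW,Zlatos}. We establish both
conditions for the Stokes flow through a random bed. Throughout,
$\Pe=U\ell/\Df$, where $U$ is the superficial velocity, $\ell$ is the
cell size of the disorder, and $\Df$ is the molecular diffusivity.

We first specify the model, with $\ell$, $U$, and $\ell^2/\Df$ as the
units of length, fluid velocity, and time. As in the lattice disorder
of Ref.~\cite{DP}, the cells $Q_z=z+[0,1)^3$, $z\in\mathbb Z^3$, are
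filled independently with a common law. A cell is empty with a
probability strictly between $0$ and $1$. Otherwise it holds finitely
many balls of radius at least $\delta>0$, at distance at least $\delta$
from each other and from the faces of the cell. Their sizes and
positions are otherwise arbitrary, so every volume fraction $0<\phi<1$
is covered. Let $S$ be the solid, $Q=Q_0$, and $e$ a unit vector. The
flow obeys
\begin{gather}
\nabla^2u=\nabla p\ \text{ off }S,\qquad \nabla\cdot u=0,\nonumber\\
u=0\ \text{ on }S,\qquad \E\int_Q u=e .
\label{stokes}
\end{gather}
We require that $\E\int_Q(|u|^2+|\nabla u|^2)<\infty$ and that $u$ be
stationary, meaning that a lattice shift of the bed shifts $u$.

The tracer obeys $dX=\Pe\,u(X)\,dt+\sqrt2\,d\mathcal B$, where
$\mathcal B$ is a Brownian motion, and it is reflected normally at the
balls. It starts uniformly in the fluid, so the bed and the initial
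point are averaged with
$\langle\,\cdot\,\rangle=(1-\phi)^{-1}\E\int_{Q\setminus S}$. Its mean
speed along $e$ is $\Pe\,V$, where $V=1/(1-\phi)$. Let $\sigma^2(t)$ be
the variance of $e\cdot(X_t-X_0)$. Our result is the following.

\emph{Theorem. There are constants $0<c\le C<\infty$, depending only on
$e$ and the law of a cell, such that for all $t>0$ and all $\Pe\ge0$}
\begin{equation}
c\le\frac{\sigma^2(t)}{t+\Pe^2\min(t,t^2)}\le C .
\label{main}
\end{equation}

The proof rests on three statements. Statement (A) bounds the velocity
fluctuations, (B) constructs an obstacle with a robust trap, and (C)
shows that the bed imitates this obstacle. Standard facts about the
Stokes equations (the Bogovskii operator, local regularity, and
uniqueness for the exterior problem) are taken from Ref.~\cite{Galdi}.

We begin with two ways of modifying a flow. Write $\|v\|_A$ and
$\|v\|_{1,A}$ for the $L^2$ and $H^1$ norms on a set $A$, omitting $A$
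for the whole domain. Write $(v,w)=\int\nabla v:\nabla w$ and
$[Z]_q=(\E|Z|^q)^{1/q}$. A locally $H^1$ field is \emph{admissible} if
it is divergence free and vanishes on $S$. The Stokes equation says
that $(u,\zeta)=0$ for every compactly supported admissible $\zeta$. We
use repeatedly that a compactly supported divergence-free field has
zero integral.

The first modification is Tartar's \cite{Tartar}. If $v$ is divergence
free in the balls of $Q_z$, there is a divergence-free
$T_zv\in H^1_0(Q_z)$, linear in $v$, with
\begin{equation}
T_zv=v\ \text{ on }S\cap Q_z,\qquad
\|T_zv\|_{1,Q_z}\le C\|v\|_{1,Q_z}.
\label{T}
\end{equation}
To obtain it, cut $v$ off in a shell of thickness $\delta/3$ around
each ball and remove the divergence in that shell with the Bogovskii
operator.

The second modification is a cutoff at large scales. Let
$\Lambda_R=(-R,R)^3$ and $A_R=\Lambda_{2R}\setminus\Lambda_R$, with $R$
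a power of two. Divide $A_R$ into $56R^2$ columns of $R$ cells, and cut
each column into segments containing one occupied cell apiece. Call
$A_R$ \emph{good} if no column is empty and the segment lengths $m$
satisfy $\sum m^4\le C_0R^3$. The lengths have exponential tails.
Truncating them at $R^{1/8}$ and applying Hoeffding's inequality to the
independent columns gives, for large $C_0$,
\begin{equation}
\mathbb P(A_R\text{ is not good})\le C\exp(-cR^{1/8}).
\label{good}
\end{equation}
On a segment, an admissible $v$ obeys $\|v\|\le Cm\|\nabla v\|$, and
hence $\|v\|_{L^{6/5}}\le Cm^{4/3}\|\nabla v\|$. On a good shell,
H\"older's inequality therefore gives
\[
\|v\|_{A_R}+\|v\|_{L^{6/5}(A_R)}\le CR\|\nabla v\|_{A_R}.
\]
Let $\chi$ be a fixed smooth cutoff dilated by $R$, equal to $1$ on
$\Lambda_R$ and $0$ outside $\Lambda_{2R}$. Let $B\in H^1_0(A_R)$ be
the Bogovskii solution of $\nabla\cdot B=v\cdot\nabla\chi$. Then
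$\|\nabla B\|_{L^s}\le CR^{-1}\|v\|_{L^s(A_R)}$ for $s=2$ and $s=6/5$,
and $\|B\|\le C\|\nabla B\|_{L^{6/5}}$. The field
\begin{equation}
\hat v_R=\chi v-B+\textstyle\sum_zT_zB
\label{cut}
\end{equation}
is admissible, equals $v$ in $\Lambda_R$, and vanishes outside
$\Lambda_{2R}$. On a good shell it satisfies
\begin{equation}
\|\nabla\hat v_R\|_{A_R}\le C\|\nabla v\|_{A_R}.
\label{cutbound}
\end{equation}
Almost surely all large shells are good. Hence every admissible field
with $\nabla v\in L^2(\mathbb R^3)$ is a limit, in energy, of compactly
supported ones.

We can now bound the fluctuations of the flow.

\emph{(A) Equation~(\ref{stokes}) has a unique solution. All moments of
$\|u\|_{1,Q}$ are finite, and for $R$ a power of two
\begin{equation}
\Big[\int_{\Lambda_R}(u-e)\Big]_2\le CR^{7/4}.
\label{var}
\end{equation}
If finitely many cells are resampled, the change $\xi$ in $u$ almost
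surely has $\nabla\xi\in L^2(\mathbb R^3)$ and $\xi\in L^6(\mathbb R^3)$.}

We combine concentration with hole filling, a strategy from
quantitative homogenization \cite{GO,DG}. We work first on the torus
obtained from $\Lambda_L$, with $L$ a power of two and all constants
independent of $L$. For $R\ge L$, $\Lambda_R$ denotes the whole torus.
Let $\mathcal D$ be the space of admissible fields of zero mean, and
let $u$ minimize $(u,u)$ among admissible fields of mean $e$. Then
$(u,\zeta)=0$ for $\zeta\in\mathcal D$. Comparison with
$e-\sum_zT_ze$ gives $(u,u)\le CL^3$. Consequently
\begin{equation}
a_z:=\|u\|^2_{1,Q_z}\le CL^3,\qquad
\E\|\nabla u\|^2_{\Lambda_R}\le CR^3 .
\label{apriori}
\end{equation}
We must bound $M_q=[a_0]_q$ uniformly in $L$.

Let $r\le L$ be the least power of two such that $A_R$ is good whenever
$r\le R\le L/2$. Let $r_z$ be the same quantity centered at $z$. By
Eq.~(\ref{good}), $r$ has a stretched exponential tail, and
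$[r]_q\le(Cq)^C$. Sobolev's inequality is scale invariant, and it gives
\begin{equation}
\|v\|_{1,Q_z}\le C\|\nabla v\|_{z+\Lambda_{2r_z}}
\label{sob}
\end{equation}
for admissible $v$ if $r_z<L$, and for $v\in\mathcal D$ in all cases.
On a good shell, testing with $\hat u_R$ gives
$\|\nabla u\|^2_{\Lambda_R}\le C\|\nabla u\|^2_{A_R}$. Adding a
multiple of the left side to both sides gives
$\|\nabla u\|^2_{\Lambda_R}\le2^{-\alpha}\|\nabla u\|^2_{\Lambda_{2R}}$
for a fixed $\alpha\in(0,1]$. Iteration yields, for $R\le L$,
\begin{equation}
a_0\le C(r/R)^\alpha\big(\|\nabla u\|^2_{\Lambda_R}+a_0\big),
\label{hole}
\end{equation}
where the last term makes the inequality trivial when $2r>R$.

Next we change the contents of one cell $Q_z$, marking the new
quantities with primes. Put $\xi=u'-u$. Since $\xi-T_z\xi\in\mathcal D$
and $\xi+T_z'u\in\mathcal D'$,
\[
(\xi,\xi)=-(u',T'_zu)-(u,T_z\xi).
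\]
Because $\xi$ has zero mean, $\|\xi\|_{1,Q_z}\le C\|\nabla\xi\|$. With
Eq.~(\ref{T}) this gives
\begin{equation}
\|\nabla\xi\|^2\le Ca_z .
\label{change}
\end{equation}
Consider a functional $\lambda(v)=\int(g\cdot v+H:\nabla v)$, where $g$
and $H$ are supported in $\Lambda_R$ and $\|g\|+\|H\|\le1$. They may
depend on the unprimed bed. Let $w\in\mathcal D$ solve
$(w,\zeta)=\lambda(\zeta)$ for all $\zeta\in\mathcal D$. Using
$(w,u)=0$ and $w-T'_zw\in\mathcal D'$, we find
\[
\lambda(\xi)=(u',T'_zw)-(w,T_z\xi)+\lambda(T_z\xi).
\]
Whatever the new contents of the cells, the sum of $\lambda(\xi)^2$ over
$z$ is thus at most
\[
\mathcal V=C\sum_za_z\big(\|w\|^2_{1,Q_z}+\|g\|^2_{Q_z}+\|H\|^2_{Q_z}\big).
\]

To estimate $\mathcal V$, let $r_*$ be the largest $r_z$ among the
cells of $\Lambda_R$. The identity $(w,w)=\lambda(w)$ and
Eq.~(\ref{sob}) give $\|\nabla w\|^2\le Cr_*^3$. For
$R'\ge\max(r,R)$, testing with $w-\hat w_{R'}$ shows that the energy of
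$w$ outside $\Lambda_{2R'}$ is at most $2^{-\alpha}$ times its energy
outside $\Lambda_{R'}$, after decreasing $\alpha$ if necessary.
Therefore
\[
\int(1+|x|/R)^{\alpha/2}|\nabla w|^2\le Cr_*^4 .
\]
Let $b_y$ be the sum of $a_z$ over those $z$ for which
$z+\Lambda_{2r_z}$ meets $Q_y$. By Eq.~(\ref{sob}),
\[
\mathcal V\le Cr_*^4\max_y\,b_y\,(1+|y|/R)^{-\alpha/2}.
\]
H\"older's inequality and the tail of $r$ give
$[b_y]_{2q}\le(Cq)^CM_{4q}$. Bounding the $2q$th power of each maximum
by the corresponding sum, we obtain for $q\ge8/\alpha$
\begin{equation}
[\mathcal V]_q\le(Cq)^CR^{3/q}M_{4q}.
\label{V}
\end{equation}

We now use the following moment inequality \cite{BBLM}. If $Z$ is a
function of independent variables and $Z'_z$ is its value when the
$z$th variable is resampled, then for $q\ge1$
\[
\big[(Z-\E Z)_+^2\big]_q\le Cq\,
\Big[\sum_z\E'(Z-Z'_z)_+^2\Big]_q ,
\]
where $\E'$ averages over the resampling. Take
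$Z=\|\nabla u\|_{\Lambda_R}$, $g=0$, and $H=\nabla u/Z$ on $\Lambda_R$
(or $H=0$ if $Z=0$). Then $Z-Z'_z\le-\lambda(\xi)$, so
$[Z^2]_q\le CR^3+Cq[\mathcal V]_q$. Inserting this into
Eq.~(\ref{hole}) gives
\[
M_q\le(Cq)^C\big(R^3+R^{-\alpha/2}M_{8q}\big).
\]
By Eq.~(\ref{apriori}), this also holds for $R>L$. Choosing $R$ to be a
suitable power of $Cq$ gives $M_q\le(Cq)^{C}+q^{-1}M_{8q}$. We iterate
this inequality. The product of the first $j$ factors $(8^iq)^{-1}$
decays faster than any exponential in $j$, so the resulting series
converges. The remainder tends to zero because $a_0\le CL^3$. Thus every
$M_q$ is bounded uniformly in $L$. The Efron--Stein inequality and
Eq.~(\ref{V}), with $H=0$, $g$ constant on $\Lambda_R$, and $q\ge6$,
then bound the variance of $\int_{\Lambda_R}u$ by $CR^{3}R^{1/2}$. This
is Eq.~(\ref{var}).

To pass to infinite volume, solve the periodic problem for the cells in
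$y+\Lambda_L$ and average over the lattice points $y\in\Lambda_L$. On
any fixed bounded set, all but a fraction $O(1/L)$ of the terms see the
true bed. A lattice shift also alters only a fraction $O(1/L)$ of the
terms. Any weak limit in mean square is therefore a stationary solution
of Eq.~(\ref{stokes}). The moment bounds, Eq.~(\ref{var}), and
Eq.~(\ref{change}) with its Sobolev consequence all survive, because
they bound norms.

For uniqueness, let $v$ be the difference of two solutions. It has zero
mean, so by the ergodic theorem $v(R\,\cdot)$ tends weakly to zero in
$L^2(A_1)$. The Bogovskii operator is compact on $L^2(A_1)$, so
$\|B\|_{1,A_R}=o(R^{3/2})$ in Eq.~(\ref{cut}). Then $(v,\hat v_R)=0$
gives $\int\chi|\nabla v|^2=o(R^3)$, and $v=0$. This proves (A).

Having controlled the fluctuations, we turn to hold-up. A \emph{trap}
is a Lipschitz function $F\ge0$, not identically zero, that has compact
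support and is constant along streamlines. For a finite union $K$ of
disjoint solid ellipsoids, let $u_K$ be the Stokes flow that vanishes
on $K$ and tends to $e_3$ at infinity.

\emph{(B) There are such a $K$, a compact set $\mathcal T$ disjoint
from $K$, and an integer $k$ with the following property. Every
divergence-free field on $\mathbb R^3$ that is smooth near $\mathcal T$
and sufficiently close to $u_K$ in $C^k(\mathcal T)$ has a trap
supported in $\mathcal T$.}

We start from a classical consequence of the exact solution for two
spheres. If two equal spheres are held on a line parallel to a uniform
stream, with centers less than about $3.57$ radii apart, the flow
separates and contains closed eddies \cite{Davis}. Fix such a pair
$K_0$ of disjoint spheres, and let $u_0$ be its flow. In cylindrical
coordinates $(s,\theta,x_3)$, the flow has no swirl and has an analytic
stream function $\psi(s,x_3)$. The function $\psi$ has an extremum
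inside an eddy. By Sard's theorem, there is an annulus $\mathcal A$ in
the meridian half plane, away from the axis and the spheres, that is
filled by regular closed streamlines $\psi_0\le\psi\le\psi_1$. Rotating
an arc transverse to them about the axis gives a section with
coordinates $(\psi,\theta)$ and flux element $d\psi\,d\theta$. The
return map of $u_0$ on this section is the identity. Such an eddy is
not robust, and we stabilize it by adding swirl.

The field $\Omega(s,x_3)\,s\,e_\theta$ is a Stokes flow if
\[
\partial_s^2\Omega+3s^{-1}\partial_s\Omega+\partial_3^2\Omega=0 .
\]
Solve this equation in $\mathcal A$, with $\Omega=0$ on one boundary
curve and $\Omega=1$ on the other. The integral
$\Theta(\psi)=\oint\Omega\,dt$ over one period of $u_0$ is continuous,
and it is analytic for $\psi_0<\psi<\psi_1$. It is zero at one end and
positive at the other, so $\Theta'\ne0$ on some compact interval
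$I\subset(\psi_0,\psi_1)$. Let $\mathcal T$ be the solid of revolution
on which $\psi\in I$. Multiply $\Omega\,s\,e_\theta$ by a smooth
function of $\psi$ that equals $1$ near $I$ and vanishes near $\psi_0$
and $\psi_1$, and extend by zero. The result $v_{\rm sw}$ is the Stokes
flow outside $K_0$ driven by an axisymmetric force density
$\gamma\,e_\theta$. The support of $\gamma$ avoids $\mathcal T$ and
lies where $u_0\neq0$.

Passive obstacles can supply this force. A prolate spheroid of fixed
shape and unit size has drag coefficients $\mu_\perp>\mu_\parallel$
across and along its axis \cite{HB}. Hold it in a uniform stream $u_0$
with its axis along $u_0/|u_0|\pm e_\theta$. It then exerts on the
fluid the force
\[
-\tfrac12(\mu_\perp+\mu_\parallel)u_0
\pm\tfrac12(\mu_\perp-\mu_\parallel)|u_0|\,e_\theta ,
\]
and this force scales linearly with size. Choose the sign to be that of
$\gamma$, and weight the force by the density
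$2|\gamma|/\{(\mu_\perp-\mu_\parallel)|u_0|\}$. The resulting force
density is $\gamma\,e_\theta$ plus an axisymmetric meridional force. It
drives the flow $v=v_{\rm sw}+v_{\rm mer}$, where $v_{\rm mer}$ is
axisymmetric and has no swirl. Let $G$ be the Green tensor outside
$K_0$. A Riemann sum
\[
\tilde v=\textstyle\sum_iG(\,\cdot\,,y_i)f_i
\]
approximates $v$ as well as we please in any $C^k(\mathcal T)$. Here
$f_i$ is the force of a spheroid of some size $m_i>0$ in the stream
$u_0(y_i)$.

Let $K$ consist of $K_0$ and spheroids of size $\epsilon m_i$ at the
points $y_i$. Then, for every $k$,
\begin{equation}
u_K=u_0+\epsilon\tilde v+O(\epsilon^{3/2})
\quad\text{in }C^k(\mathcal T).
\label{expand}
\end{equation}
To see this, let $G_0$ be the Oseen tensor, and let $U_i$ be the
decaying flow in free space that equals $-u_0(y_i)$ on the $i$th
spheroid. Away from $y_i$ it equals
$\epsilon G_0(\,\cdot\,,y_i)f_i+O(\epsilon^2)$. The Stokes flow
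\[
u_0+\textstyle\sum_i\{U_i+\epsilon(G-G_0)(\,\cdot\,,y_i)f_i\}
\]
violates no slip by $O(\epsilon^2)$ on $K_0$. On the spheroids it does
so by $O(\epsilon)$, with bounded gradient. These errors have a
divergence-free extension whose gradient has $L^2$ norm
$O(\epsilon^{3/2})$. The minimum dissipation principle and interior
regularity give Eq.~(\ref{expand}).

Adding $\epsilon v_{\rm mer}$ to $u_0$ leaves the return map equal to
the identity, because the streamlines remain closed meridional curves.
Adding $\epsilon v_{\rm sw}$ advances $\theta$ by $\epsilon\Theta(\psi)$.
The return map of $u_K$ is therefore
$P={\rm id}+\epsilon Y+O(\epsilon^{3/2})$, where the vector field $Y$
is independent of $\epsilon$ and as close to $(0,\Theta(\psi))$ as we
please. Take $\epsilon=1/n$. Then $P^n$ is an Euler scheme for $Y$, and
on a slightly smaller annulus it converges with all derivatives to the
time-one map of $Y$. By fixing first the Riemann sum and then $n$, we
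can bring $P^n$ arbitrarily close, in any given $C^k$ norm, to the
twist map
\begin{equation}
(\psi,\theta)\mapsto(\psi,\theta+\Theta(\psi)).
\label{twist}
\end{equation}
With $n$ fixed, this remains true for every field close enough to
$u_K$. The return map of such a field preserves the flux element of
that field, which a small change of the coordinate $\psi$ reduces to
$d\psi\,d\theta$. The map is also exact, meaning that the signed area
between a circle and its image is zero. Indeed, that strip and the
streamlines joining its edges form a closed surface, and the field is
divergence free in all of space.

We apply the KAM theorem in the following form
\cite{Lazutkin,Poschel,Shang}. If $\Theta$ is analytic and
$\Theta'\neq0$, there is a $k$ such that every smooth, exact,
area-preserving map sufficiently $C^k$ close to Eq.~(\ref{twist}) has
invariant circles $\{J=\iota\}$ inside the annulus, for all $\iota$ in
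a compact set $\mathcal C$ of positive measure. Here $J$ is a $C^1$
function with $\partial_\psi J>0$. Let $\kappa(\iota)$ be the smaller
of the measures of $\mathcal C$ below and above $\iota$. This function
is Lipschitz, compactly supported, nonzero, and constant on every gap
of $\mathcal C$. The circles and the gaps between them are invariant
under $P^n$, so $\kappa\circ J$ is invariant too. Hence
$\sum_{i=0}^{n-1}\kappa\circ J\circ P^{-i}$ is invariant under $P$.
Its extension along streamlines is a trap, which proves (B).

It remains to find this structure in the bed. The plan of pairing a
robust example with a positive probability of approximating it follows
work on Gaussian Beltrami fields \cite{EPR}. Our flow is not Gaussian
and depends on the whole bed, so the approximation needs a different
argument.

\emph{(C) Let $K$ be as above and let $\mathcal T$ be a compact set
disjoint from it. Outside any given null set of beds there is a
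sequence of beds whose flows, after a rotation, a dilation, and
multiplication by a constant, converge to $u_K$ in every
$C^k(\mathcal T)$.}

We first show that large voids can carry nearly uniform flow. For every
integer $\rho\ge1$ and every $\eta>0$, the event
\begin{equation}
\Lambda_\rho\text{ is empty and }\
\|\nabla u\|_{\Lambda_\rho}<\eta\Big|\int_Qu\Big|
\label{void}
\end{equation}
has positive probability. Suppose that it does not. Let $u^R$ be the
flow obtained by emptying $\Lambda_R$. An empty cell has positive
probability, so almost surely $u^R$ violates the inequality in every
lattice translate of $\Lambda_\rho$ inside $\Lambda_R$. With
Poincar\'e's inequality in these translates, this gives
\begin{equation}
\|u^R\|_{1,\Lambda_{R'}}\le C\|\nabla u^R\|_{\Lambda_{R'}},
\qquad\rho\le R'\le R,
\label{false}
\end{equation}
for integers $R'$, where $C$ may now depend on $\rho$ and $\eta$. Put
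$\mathcal N=\|u^R\|_{1,\Lambda_R}$. The interior Stokes estimate
$\|\nabla u^R\|_{\Lambda_{R-d}}\le C\mathcal N/d$ and Eq.~(\ref{false})
give $\|u^R\|_{1,\Lambda_{R-d}}\le C\mathcal N/d$.

Let $\xi=u^R-u$, and let $T$ be the sum of the $T_z$ of the original
bed over the cells of $\Lambda_R$. If $\zeta$ is compactly supported
and admissible for the emptied bed, then $\zeta-T\zeta$ is admissible
for the original one, and so $(\xi,\zeta)=-(u,T\zeta)$. By (A) and
Eq.~(\ref{cutbound}) we may take $\zeta=\xi$. Since $Tu$ is admissible,
$(u,Tu)=0$, and
\[
\|\nabla\xi\|^2=-(u,Tu^R)\le C\mathcal N
\Big(\frac{\|\nabla u\|_{\Lambda_R}}d+
\|\nabla u\|_{\Lambda_R\setminus\Lambda_{R-d}}\Big).
\]
By the ergodic theorem, $R^{-3}\|\nabla u\|^2_{\Lambda_R}$ has a limit
as $R\to\infty$. The limit is positive because $u$ is not constant.
Taking $d$ to be an arbitrarily small fraction of $R$ shows that
$\|\nabla\xi\|^2=o(R^{3/2})\,\mathcal N$. Equation~(\ref{false}) also
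gives $\mathcal N\le C(\|\nabla\xi\|+R^{3/2})$. Hence
$\|\nabla\xi\|=o(R^{3/2})$ and $\mathcal N=O(R^{3/2})$. But then
\[
\|\nabla u\|_{\Lambda_{R/2}}\le\|\nabla\xi\|+C\mathcal N/R=o(R^{3/2}),
\]
which contradicts the positivity of the limit.

Now choose a bed satisfying Eq.~(\ref{void}) with $\rho=j^2$ and
$\eta=1/j$. Let $O_j$ be a rotation taking $e_3$ to the direction of
$\int_Qu$. Put balls into every cell that meets $jO_jK$, so that the
cluster will act as a solid body, as in the homogenization of
perforated domains \cite{Allaire}. There are countably many finite sets
of cells, so by Fubini's theorem the bed and the new contents can be
chosen to satisfy (A) and to avoid the given null set. Rescale both the
old and the new flow by
\[
u\mapsto\Big|\int_Qu\Big|^{-1}O_j^{-1}u(jO_jx),
\]
and call the results $\bar v_j$ and $v_j$.

By Eq.~(\ref{void}) and Sobolev's inequality, $\bar v_j\to e_3$ in
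$H^1$ on every fixed ball. The difference $\xi_j=v_j-\bar v_j$ is
orthogonal in energy to all finite-energy fields admissible for the new
bed. It therefore has the least energy among divergence-free fields
with the same values on the new solid. A divergence-free cutoff of
$-\bar v_j$ to a fixed ball around $K$ is one such field. Thus
$\nabla\xi_j$ is bounded in $L^2(\mathbb R^3)$ and $\xi_j$ is bounded
in $L^6(\mathbb R^3)$. Poincar\'e's inequality in the filled cells
gives $\|v_j\|_K\le C/j$. Any weak limit of $v_j$ therefore vanishes on
$K$, solves the Stokes equations outside $K$, and differs from $e_3$ by
an $L^6$ field of finite energy. By uniqueness it is $u_K$. Interior
regularity upgrades the convergence on $\mathcal T$ and proves (C).

Statements (B) and (C) show that the beds whose flow has a trap in the
fluid do not form a null set. For an integer $N$, let $F_z$ be the
supremum of all functions that are nonnegative, have Lipschitz constant
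at most $1$, are constant along streamlines, and vanish on $S$ and
outside $z+\Lambda_N$. The supremum has the same properties, and for
large $N$ it is nonzero with positive probability. The sum
$W=\sum_zF_z$ is then stationary, bounded, and Lipschitz, and
\begin{equation}
u\cdot\nabla W=0,\qquad\langle W\rangle>0,\qquad
\langle W\,u\cdot e\rangle=0 .
\label{W}
\end{equation}
The last identity holds because $F_z\,u\cdot e$ is the divergence of
the compactly supported field $(x\cdot e)F_zu$.

We are now ready to bound the dispersion coefficient, using the method
of moments of Aris \cite{Aris}. By (A) and boundary regularity,
$\sup_Q|u|$ has moments of all orders, so $u$ grows more slowly than
any power of $|x|$. The tracer therefore exists for all time, preserves
the uniform distribution in the fluid, and has finite moments of
displacement. Let $h_t(x)$ be the Brownian average of
$e\cdot(X_t-x)-\Pe\,Vt$ for a tracer started at $x$, and put
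$f=u\cdot e-V$. Then $h_0=0$ and
$\partial_th=\nabla^2h+\Pe\,(u\cdot\nabla h+f)$, with $e+\nabla h$
tangent to the balls. For stationary test functions $\Phi$,
\begin{equation}
\langle\Phi\,\partial_th\rangle+\langle\nabla\Phi\cdot(e+\nabla h)\rangle
=\Pe\,\langle\Phi\,(u\cdot\nabla h+f)\rangle .
\label{weak}
\end{equation}
It\^o's formula writes the centered displacement as $h_t(X_0)$ plus
$\sqrt2\int_0^t(e+\nabla h_{t-\tau})(X_\tau)\cdot d\mathcal B_\tau$.
Hence
\begin{equation}
\sigma^2(t)=\langle h_t^2\rangle+
2\int_0^t\langle|e+\nabla h_\tau|^2\rangle\,d\tau .
\label{aris}
\end{equation}

The upper bound requires the infrared estimate
\begin{equation}
|\langle f\Phi\rangle|\le C\langle|\nabla\Phi|^2\rangle^{1/2}.
\label{ir}
\end{equation}
To prove it, normalize $\langle|\nabla\Phi|^2\rangle=1$. Let $f_z$ be
the integral of $f$, and $\Phi_z$ the mean of $\Phi$, over the fluid in
$Q_z$. Poincar\'e's inequality in single cells and in adjacent pairs
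gives $|\langle f\Phi\rangle|\le C|\E f_0\Phi_0|+C$ and
$[\Phi_z-\Phi_0]_2\le C|z|$. Let $f^{(j)}$ be the average of $f_z$ over
$z\in\{0,\dots,2^j-1\}^3$. Equation~(\ref{var}) and the independence of
the solid volumes give $[f^{(j)}]_2\le C2^{-5j/4}$. Now $f^{(j+1)}$ is
the mean of eight translates of $f^{(j)}$. Moving the translations onto
$\Phi$ gives
\[
\big|\E\,(f^{(j)}-f^{(j+1)})\Phi_0\big|\le C2^{j}2^{-5j/4},
\]
and summation over $j$ proves Eq.~(\ref{ir}).

Take $\Phi=h$ in Eq.~(\ref{weak}). The term
$\langle h\,u\cdot\nabla h\rangle$ vanishes. The quantity
$\Xi=\sup_{\tau\le t}\langle h_\tau^2\rangle+\int_0^t\langle|\nabla h|^2\rangle$
therefore satisfies
\[
\Xi\le Ct+C\,\Pe\int_0^t|\langle fh\rangle|
\le Ct+C\,\Pe\min(t,t^{1/2})\,\Xi^{1/2},
\]
where we used either $\langle f^2\rangle<\infty$ or Eq.~(\ref{ir}).
Thus $\Xi\le C\{t+\Pe^2\min(t,t^2)\}$. Since $\sigma^2\le4t+4\Xi$, the
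upper bound in Eq.~(\ref{main}) follows.

For the lower bound, note first that
$\langle u\cdot(e+\nabla h)\rangle=V$. The Cauchy--Schwarz inequality
and Eq.~(\ref{aris}) give $\sigma^2\ge2tV^2/\langle|u|^2\rangle$. Next
take $\Phi=W$ in Eq.~(\ref{weak}). By Eq.~(\ref{W}), the term
$\langle W\,u\cdot\nabla h\rangle$ vanishes and
$\langle Wf\rangle=-V\langle W\rangle$. Therefore
\[
\langle Wh_t\rangle+\int_0^t\langle\nabla W\cdot(e+\nabla h)\rangle
=-\Pe\,V\langle W\rangle\,t .
\]
A second use of the Cauchy--Schwarz inequality gives
\begin{equation}
\sigma^2(t)\ge\frac{\Pe^2V^2\langle W\rangle^2\,t^2}
{\langle W^2\rangle+\frac12t\langle|\nabla W|^2\rangle}.
\label{lower}
\end{equation}
The function $W$ depends on neither $t$ nor $\Pe$, so the two lower
bounds complete the proof of the theorem. In physical units, the
dispersion coefficient $D(t)=\sigma^2/2t$ obeys
\begin{equation}
D(t)\asymp\Df+U^2\min\big(t,\ \ell^2/\Df\big),
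\label{final}
\end{equation}
where $\asymp$ means equality up to constant factors that depend only
on the statistics of the bed and the direction of the flow.

Equation~(\ref{final}) bears on both sides of the earlier debate. At
any finite P\'eclet number there is no divergence in time, logarithmic
or otherwise. This proves the finiteness argued for in
Refs.~\cite{DP,KB,KHS} and extends it to all volume fractions. Without
molecular diffusion, on the other hand, there is a divergence stronger
than the one proposed in Ref.~\cite{LF}. A positive fraction of the
fluid remains in bounded regions while the mean advances, so $D(t)$
grows linearly in $t$. Diffusion stops this growth at a time of order
$\ell^2/\Df$ and leaves $D\asymp\Df\Pe^2$. At fixed $\phi$, however
small, neither the linear law of Ref.~\cite{DP} nor a $\Pe\ln\Pe$ law
is the limiting behavior. The calculation of Ref.~\cite{DP} integrates
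the velocity correlation along the straight mean path, which trapped
tracers do not follow.

The result has limits. We treat creeping flow past separated spheres in
independent cells. We bound $D(t)$ at all times but do not prove that
it converges as $t\to\infty$. Our traps are rare clusters of many
spheres, and we have no useful estimate of the constant $c$, nor any
uniformity as $\phi\to0$. The mechanical and boundary-layer laws may
therefore hold over a very wide range of $\Pe$, or when the dilute
limit is taken first.

Rare clusters of obstacles, absent from mean-field theory, thus fix the
order of the dispersion coefficient at high P\'eclet number for every
volume fraction.

\end{document}
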